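\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\nxt}{\operatorname{next}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\Chase}{\mathrm{Chase}}

\title{Cubic Bounds for Randomized Generalized $k$-Server\\ on General Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

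\begin{document}
\maketitle

\begin{abstract}
The generalized $k$-server problem has one server in each of $k$ metric spaces. A request offers one point per space, and one of these points must be covered. The randomized competitive ratio is $\Theta(k\log k)$ on uniform metrics, but on general metrics it is a tower of height about $k$. We show that the ratio is polynomial in $k$ and $\log\Delta$, where $\Delta$ is the largest distance divided by the smallest. On arbitrary metric spaces, finite or infinite, we give a randomized algorithm with ratio
\[
O\bigl(k^2(k+\log\Delta)\log^3(2k\Delta)\bigr).
\]
We also prove a lower bound of $\Omega(k^3)$ with $\Delta$ polynomial in $k$, so the exponent $3$ is optimal. For weighted $k$-server the corresponding bounds are $O(k\log^3(2k\Delta))$ and $\Omega(k)$. The main step is to select online a small set of requests such that some $9$-approximate offline solution moves only at these requests. The lower bound uses light servers to test constraints on heavy servers, each of which stores $\Theta(k^2)$ bits.
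\end{abstract}

\section{Introduction}

Koutsoupias and Taylor~\cite{KT04} proposed the \emph{generalized $k$-server problem} as a test case for a general theory of online computation. There are metric spaces $M_1,\dots,M_k$, with one server in each. A request names a point of every space. Before it sees the next request, the algorithm must have at least one server on a named point, and it pays the distance that its servers travel. If the spaces are scaled copies of one space and each request names the copies of one point, this is the \emph{weighted $k$-server problem}~\cite{FR94}. With equal scales it is the $k$-server problem~\cite{MMS90}.

\paragraph{Uniform metrics.}
Suppose first that all nonzero distances are $1$. After work of Bansal, Eli\'a\v{s}, Koumoutsos, and Nederlof~\cite{BEKN18} and of Bienkowski, Je\.z, and Schmidt~\cite{BJS19}, Hwang~\cite{Hwa26} showed that the randomized competitive ratio is then $\Theta(k\log k)$. If every space is uniform but has its own scale, the ratio is $\exp(\Theta(k))$. The lower bound is due to Ayyadevara and Chiplunkar~\cite{AC21}, and the upper bound to Hwang, who built on Bijoy, Mondal, and Chiplunkar~\cite{BMC26}.

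\paragraph{General metrics.}
For twenty years, a ratio independent of the spaces was known only for $k=2$~\cite{SS06}. Faghfoor Maghrebi and Zhang~\cite{FZ26} recently obtained one for three weighted servers, and Bienkowski~\cite{Bie26} and Celli et al.~\cite{CCC26} obtained one for generalized $k$-server for every $k$. Celli et al.\ also showed that the best such ratio is a tower of height about $k$, even with randomization.

Any moderate guarantee must therefore depend on the spaces. The two usual parameters are the number $n$ of points per space and the \emph{aspect ratio} $\Delta$, which is the largest distance in any of the spaces divided by the smallest nonzero one. Treating the problem as a metrical task system gives $O(k^2\log^2n)$~\cite{BCLL21}, which says nothing even about an infinite uniform metric. Running Hwang's algorithm as if all distances were equal gives $O(\Delta k\log k)$. For the ordinary $k$-server problem, Bubeck et al.~\cite{BCLLM18} showed that one can go from uniform to arbitrary metrics at a price that is only logarithmic in $\Delta$. We ask whether generalized $k$-server likewise has a ratio polynomial in $k$ and $\log\Delta$, and what its degree in $k$ is.

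\subsection{Our results}

It has such a ratio, and the degree is three. Distances are scaled so that every nonzero distance lies in $[1,\Delta]$. The adversary is oblivious throughout.

\begin{theorem}\label{thm:upper}
For all metric spaces $M_1,\dots,M_k$ with nonzero distances in $[1,\Delta]$, where $\Delta=\infty$ is allowed, there is a randomized online algorithm for generalized $k$-server such that every request sequence $\rho$ satisfies
\[
\E[\ALG(\rho)]\le O\bigl(k^2(k+\log\Gamma)\log^3\Gamma\bigr)\cdot\OPT(\rho),
\qquad \Gamma=2+\min\{k\Delta,\OPT(\rho)\}.
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
For every large $k$ there are $k$ finite weighted uniform metrics with $\Delta=O(k^{15})$ on which every randomized algorithm for generalized $k$-server has competitive ratio $\Omega(k^3)$.
\end{theorem}

For weighted $k$-server, $\Delta$ is the aspect ratio of the underlying metric times the ratio of the largest weight to the smallest.

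\begin{theorem}\label{thm:weighted}
Weighted $k$-server has an $O(k\log^3(2k\Delta))$-competitive randomized algorithm on every metric space. For every large $k$ there are a finite uniform metric and weights with $\Delta=O(k^3)$ for which every randomized algorithm has ratio $\Omega(k)$.
\end{theorem}

\begin{corollary}
Fix $p\ge16$. Over all instances of aspect ratio at most $k^p$, the randomized competitive ratio is $\widetilde\Theta(k^3)$ for generalized $k$-server and $\widetilde\Theta(k)$ for weighted $k$-server. In both cases the two bounds differ by a factor $O(\log^3k)$.
\end{corollary}

\begin{proof}
Put $\log\Delta=O(\log k)$ in the upper bounds. The instances in both lower bounds have aspect ratio at most $k^{16}$ for large $k$.
\end{proof}

The upper bounds have no additive term and do not depend on the number of points. Through its dependence on $\OPT$, Theorem~\ref{thm:upper} also applies to graphs of infinite diameter. It implies that every instance with a tower-type randomized ratio has a tower-type aspect ratio.

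The same algorithm handles requests that name several points per space (Theorem~\ref{thm:sets}). One of its components chases sets of $w$ points with ratio $O(\log w\log^2(2\Delta))$ (Corollary~\ref{cor:chase}). Table~\ref{tab:bounds} lists the bounds.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}lll@{}}
\hline
Problem & Previous upper bounds & This paper\\
\hline
generalized $k$-server & tower in $k$~\cite{CCC26}, $O(\Delta k\log k)$~\cite{Hwa26} & $O(k^3\log^4(2k\Delta))$, $\Omega(k^3)$\\
weighted $k$-server & tower in $k$~\cite{CCC26}, $O(W\log^2k)$~\cite{Ope26} & $O(k\log^3(2k\Delta))$, $\Omega(k)$\\
chasing $w$-point sets & $O(w^2)$~\cite{BCR22} & $O(\log w\log^2(2\Delta))$\\
\hline
\end{tabular}
\caption{Randomized ratios on general metrics that do not depend on the number of points. Here $W\le\Delta$ is the ratio of the weights. The bounds linear in $\Delta$ or $W$ come from running the cited algorithm while ignoring the distances or the weights. Our lower bounds hold for $\Delta=k^{O(1)}$.}
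\label{tab:bounds}
\end{table}

\subsection{Techniques}

\paragraph{Following few configurations.}
Suppose that we know a budget $R\ge\OPT$, and that at each time we can list $N$ configurations so that some cheap solution always lies in the list. We run a recursive call with budget $R/2$ until that budget is exhausted. Every surviving solution then has less than $R/2$ left to spend. We start one call with budget $R/2$ from each surviving configuration and combine these calls by exponential weights, as in~\cite{BB00,Hwa26}. With a small learning rate, the losses over all levels amount to a ratio $O(\log N\log^2R)$.

\paragraph{Finding the configurations.}
The main difficulty is to make $\log N$ polynomial in $k$ and $\log R$. Counting lazy solutions gives only $N\approx k^R$. The reason is that each move of a solution can change the time of its next move, and with it the points that the solution will use.

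We show that the times of the moves can be described with few bits. Consider a period in which the optimum pays at most $R$, and suppose that for some of its servers we have been told one point that they visit in this period. We advance greedily for as long as these servers could stand still somewhere within distance $R$ of those points. If a greedy step gets past the next move of the optimum, it needs no description. If it does not, the optimum is using a server that we have not been told about. By the skew Bollob\'as inequality, $O(k)$ bits then identify a request that reveals a position of this server. This happens at most $k$ times.

The steps cut the period into intervals, each served by one fixed configuration near the optimum. If the optimum pays more than $R/2$ in an interval, it can afford to go to that configuration and wait there. In the other intervals we recurse with $R/2$. Each part of the optimum is replaced at most once, so the total loss is a constant factor.

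\paragraph{The lower bound.}
Each of $\Theta(k)$ heavy servers stores a row of a binary matrix with $b$ columns. The adversary requires every column to be a codeword of a good code, and reveals the hidden matrix one bit at a time. With probability $1/2$, a new bit forces $\Omega(k)$ heavy servers to move, which gives a ratio $\Omega(kb)$. Codes were used in a similar way in~\cite{BJS19}. Our task is to enforce the constraints for $b=\Theta(k^2)$, although a request names only one point of each space. Servers of medium weight store the name of a point that satisfies the constraint. The requests run through all names, and light servers certify for every other name that it differs from the stored one. In lexicographic order this certificate changes only $O(k)$ times.

\subsection{Related work}

Chasing sets of $w$ points is equivalent to traversing layered graphs of width $w$~\cite{FFK98}. Without a bound on $\Delta$, its randomized ratio is $\Theta(w^2)$~\cite{BCR22,BCR23}. Bai, Coester, and Cosson~\cite{BCC24} obtained $O(\log^2w)$ for layered graphs with unit edges; in our setting a solution may also stand still at no cost. The bound on pivots in Lemma~\ref{lem:pivots} is a form of the rank argument of~\cite{BEKN18}. Using light servers to impose disjunctions on heavy ones is a standard device for weighted servers; see for instance~\cite{FR94,GKP23}. Repeating constraints until the algorithm satisfies them is the confinement technique of~\cite{BJS19,Hwa26}.

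\section{Preliminaries}\label{sec:prelim}

The spaces $(M_i,d_i)$ are disjoint. A \emph{partial configuration} is a set with at most one point of each space, and a \emph{configuration} has exactly one. We write $x_i$ for the point of $x$ in $M_i$. If $x$ and $y$ meet the same spaces, then $d(x,y)=\sum_id_i(x_i,y_i)$, with the sum taken over these spaces.

We allow a request to be any nonempty set $r\subseteq M_1\cup\dots\cup M_k$ of at most $B$ points. Generalized $k$-server has $B=k$. A partial configuration $x$ \emph{serves} $r$ if $x\cap r\ne\emptyset$. A solution for $\rho=(r_1,\dots,r_T)$ is a sequence of configurations $o_0=a,o_1,\dots,o_T$, where $a$ is the initial configuration and $o_t$ serves $r_t$. Its cost is $\sum_td(o_{t-1},o_t)$, and $\OPT(\rho)$ is the least such cost. By the triangle inequality, some optimal solution moves a server only onto a point of the current request. An algorithm is $\gamma$-competitive if $\E[\ALG(\rho)]-\gamma\OPT(\rho)$ is bounded above over all $\rho$.

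\paragraph{Budgets.}
A standard doubling argument lets us assume that a bound on $\OPT$ is known.

\begin{lemma}\label{lem:doubling}
Let $g\ge1$ be nondecreasing. Suppose that for every $R\in\{1,2,4,\dots\}$ there is a randomized procedure that starts at $a$ and serves the requests as long as their optimum is at most $R$, at expected cost at most $g(R)R$. Then some online algorithm satisfies
\[
\E[\ALG(\rho)]\le20\,g\bigl(4\min\{k\Delta,\OPT(\rho)\}\bigr)\cdot\OPT(\rho).
\]
\end{lemma}

\begin{proof}
Let $R^*$ be the least power of two that is at least $2k\Delta$, or $R^*=\infty$ if $\Delta=\infty$. The algorithm works in stages. Let $v$ be the optimum, starting from $a$, of the requests of the current stage. While $v=0$, the algorithm is at $a$. While $0<v\le R^*$, it follows the procedure whose budget is the least power of two that is at least $v$, simulated from the start of the stage. The request that makes $v>R^*$ is served by moving one server from $a$, and it completes the stage.

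We charge every change of procedure or stage as a move through $a$. The distance of a procedure from $a$ is at most the cost it has paid. So a stage with largest budget $R$ has expected cost at most $4g(R)R$, plus $2\Delta\le R^*$ if it is completed.

If no stage is completed, then $R\le\min\{2\OPT(\rho),R^*\}$ and the bound follows. Suppose that $h\ge1$ stages are completed. Every configuration is within $k\Delta$ of $a$, so the optimum pays at least $R^*-k\Delta\ge R^*/2$ in each of them. In particular, $\OPT(\rho)\ge k\Delta$. The algorithm pays at most $5(h+1)g(R^*)R^*\le20g(R^*)\OPT(\rho)$ in expectation, and $R^*\le4k\Delta$.
\end{proof}

\section{An $O(\log N\log^2R)$-competitive procedure for chasing sets}\label{sec:chase}

\subsection{Combining procedures}

The following lemma is of the kind proved by Blum and Burch~\cite{BB00}. Its case $\eta=1$ is the aggregation lemma of~\cite{Hwa26}, and we adapt that proof.

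\begin{lemma}\label{lem:combine}
Let $n$ experts move in a set of diameter at most $D>0$, and let $0<\eta\le1$. At each step some experts may stop for good, and each of the others makes a move. There is a randomized master that starts anywhere in the set and, as long as some expert is running, is at the position of a running expert after each step. For every fixed behavior of the experts, and every expert that is still running and has moved a total distance $\Lambda$, the master's expected movement is at most
\[
D+(1+1/\eta)D\ln n+(1+\eta)\Lambda .
\]
\end{lemma}

\begin{proof}
Let $\lambda_i(t)$ be the length of the move of expert $i$ at step $t$. Give a running expert the weight $\omega_i(t)=\exp(-\frac\eta D\sum_{u\le t}\lambda_i(u))$, and a stopped expert the weight $0$. Put
\[
Z_t=\sum_i\omega_i(t),\qquad \nu_t=\omega(t)/Z_t,\qquad \psi_t=\ln(Z_{t-1}/Z_t).
\]
The master follows an expert with distribution $\nu_t$, using a maximal coupling of $\nu_{t-1}$ and $\nu_t$. Reaching the first expert costs at most $D$.

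Both $\nu_{t-1}$ and $\nu_t$ are at least $\omega(t)/Z_{t-1}$ in every coordinate. So the master changes experts with probability at most $1-e^{-\psi_t}\le\psi_t$. Since relative entropy is nonnegative,
\[
0\le\sum_i\nu_t(i)\ln\frac{\nu_t(i)}{\nu_{t-1}(i)}=\psi_t-\frac\eta D\sum_i\nu_t(i)\lambda_i(t).
\]
The expected movement at step $t$ is therefore at most $D\psi_t+D\psi_t/\eta$. The claim follows from $\sum_t\psi_t\le\ln n+\eta\Lambda/D$.
\end{proof}

\subsection{The recursion}

Let $X$ be a metric space whose nonzero distances are at least $1$. Sets $S_1,S_2,\dots\subseteq X$ of size at most $N$ arrive online, where $N\ge3$. A \emph{path from $(y,s)$ to time $t$} is a sequence $x_s=y,x_{s+1},\dots,x_t$ with $x_u\in S_u$ for $s<u\le t$. Let $\opt(y,s,t)$ be the least length of such a path, or $\infty$ if there is none. This quantity is nondecreasing in $t$.

\begin{theorem}\label{thm:chase}
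For every integer $j\ge-1$ there is a randomized online procedure $\Chase_j(y,s)$ that starts at $y$ at time $s$ and has the following properties.
\begin{enumerate}[(a)]
\item It is at a point of $S_t$ at every time $t>s$ with $\opt(y,s,t)\le2^j$, and it stops at the first time at which this inequality fails.
\item It stays within distance $2^{j+1}$ of $y$.
\item Its expected movement on any fixed finite input is at most $12(j+1)^2\,2^j\ln N$.
\end{enumerate}
\end{theorem}

\begin{proof}
A path of length at most $1/2$ does not move, so $\Chase_{-1}(y,s)$ can stay at $y$.

For $j\ge0$, run $\Chase_{j-1}(y,s)$ until it stops, say at time $\tau$. If $\opt(y,s,\tau)>2^j$, stop. Otherwise let $E\subseteq S_\tau$ be the set of endpoints of the paths from $(y,s)$ to time $\tau$ of length at most $2^j$. Simulate $\Chase_{j-1}(x,\tau)$ for every $x\in E$. Follow the master of Lemma~\ref{lem:combine} for these experts, with $\eta=1/(j+1)$ and independent randomness, until the stopping condition in (a) holds.

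Suppose that $t\ge\tau$ and $\opt(y,s,t)\le2^j$. A shortest path to time $t$ passes through some $x\in E$ at time $\tau$. Its length up to $\tau$ exceeds $2^{j-1}$, so $\opt(x,\tau,t)<2^{j-1}$, and the expert $x$ is still running. This proves (a). Every expert stays within $2^j+2^j$ of $y$. This proves (b) and allows us to take $D=2^{j+2}$.

For (c), note that the stopping times depend only on the input. So the expert just found, for the last time $t$ that the procedure serves, does not depend on any random choice. Apply Lemma~\ref{lem:combine} for each outcome of the experts' randomness, and then average. If $c_j2^j$ denotes the worst expected movement of $\Chase_j$, we get
\[
c_j2^j\le(2+\eta)\,c_{j-1}2^{j-1}+2^{j+2}\bigl(1+(j+2)\ln N\bigr).
\]
Since $\ln N\ge1$, this gives
\[
c_j\le\Bigl(1+\frac1{2(j+1)}\Bigr)c_{j-1}+12(j+1)\ln N .
\]
By induction $c_{j-1}\le12j^2\ln N$. Hence $c_j\le12(j^2+j/2+j+1)\ln N\le12(j+1)^2\ln N$.
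\end{proof}

\begin{corollary}\label{cor:chase}
Chasing sets of at most $w\ge2$ points in a metric of aspect ratio $\Delta$ has randomized competitive ratio $O(\log w\log^2(2\Delta))$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:doubling} with $k=1$ to the procedures $\Chase_j(a,0)$ with $S_t=r_t$.
\end{proof}

\section{An $\widetilde O(k^3)$-competitive algorithm}\label{sec:upper}

Section~\ref{sec:checkpoints} defines a small set of times, the checkpoints, that can be recognized online. Section~\ref{sec:sparse} constructs a $9$-approximate solution that moves only at checkpoints. Section~\ref{sec:algorithm} applies Theorem~\ref{thm:chase} to the configurations that such a solution can occupy. Throughout, $L=\binom{k+B}{k}$.

\subsection{Checkpoints}\label{sec:checkpoints}

A time $t\ge s$ is a \emph{pivot of $s$} if some partial configuration serves $r_s,\dots,r_{t-1}$ but not $r_t$. The empty partial configuration shows that $s$ is a pivot of itself.

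\begin{lemma}\label{lem:pivots}
Every time has at most $L$ pivots.
\end{lemma}

\begin{proof}
The skew Bollob\'as inequality~\cite{Fra82,Kal84} states the following. Let $(A_i,A'_i)$, $i\in[m]$, be pairs of sets with $|A_i|\le B$ and $|A'_i|\le k$. If $A_i\cap A'_i=\emptyset$ for all $i$ and $A_i\cap A'_j\ne\emptyset$ for all $i<j$, then $m\le\binom{k+B}k$. Given pivots $t_1<\dots<t_m$ of $s$, take $A_i=r_{t_i}$, and let $A'_i$ be a partial configuration witnessing that $t_i$ is a pivot.
\end{proof}

Let $z$ be a partial configuration. Call $x$ \emph{$R$-close to $z$} if it meets the same spaces as $z$ and $d(x,z)\le R$. Let $\nxt_R(s,z)$ be the first time $t\ge s$ such that no partial configuration $R$-close to $z$ serves all of $r_s,\dots,r_t$. It is $\infty$ if there is no such time.

\begin{definition}
Let $R\in\{1,2,4,\dots\}$. An \emph{$R$-walk from $s$} starts in the state $(s,\emptyset)$. From a state $(t,z)$ it can take two kinds of steps.
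\begin{itemize}
\item A \emph{greedy step} leads to $(\nxt_R(t,z),z)$, provided that this time is finite.
\item A \emph{hint} leads to $(t',z\cup\{p\})$, where $t'$ is a pivot of $t$, and $p\in r_{t'}$ lies in a space that $z$ does not meet.
\end{itemize}
The walk may take at most $R+1$ greedy steps. It takes at most $k$ hints, because each hint adds a space to $z$. Let $\cW_R(s)$ be the set of times at which $R$-walks from $s$ end. The sets of \emph{checkpoints} are
\[
\cT_{1/2}(s)=\{\text{pivots of }s\},\qquad \cT_R(s)=\bigcup_{s'\in\cW_R(s)}\cT_{R/2}(s').
\]
\end{definition}

\begin{lemma}\label{lem:count}
Let $R=2^j$ with $j\ge-1$.
\begin{enumerate}[(a)]
\item $\cT_R(s)$ contains all pivots of $s$.
\item Whether $t\in\cT_R(s)$ depends only on $r_s,\dots,r_t$.
\item $|\cT_R(s)|\le L\cdot\bigl((R+2)LB\bigr)^{(k+1)(j+1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three parts follow by induction on $j$. For (a), the walk with no steps shows that $s\in\cW_R(s)$. For (b), time never decreases along a walk, and whether a step to time $t'$ is allowed depends only on the requests up to $t'$.

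For (c), consider a walk with $h$ hints. It is determined by the lengths of its $h+1$ runs of greedy steps and, for each hint, the rank of the pivot and the rank of the point in its request. By Lemma~\ref{lem:pivots}, and since $LB\ge2$,
\[
|\cW_R(s)|\le\sum_{h=0}^k(R+2)^{h+1}(LB)^h\le\bigl((R+2)LB\bigr)^{k+1}.\qedhere
\]
\end{proof}

\subsection{A solution that moves only at checkpoints}\label{sec:sparse}

Fix an optimal solution $o_0,\dots,o_T$. For an interval $I\subseteq[T]$, let $\cost(I)$ be the sum of $d(o_t,o_{t+1})$ over the $t$ with $t,t+1\in I$. A partial configuration \emph{serves $I$} if it serves $r_t$ for all $t\in I$.

\begin{lemma}\label{lem:walk}
Let $R\in\{1,2,4,\dots\}$, and let $I=[s,e)$ satisfy $\cost(I)\le R$. Then $I$ can be partitioned into intervals $J$ such that $\min J\in\cW_R(s)$ and some configuration within distance $2R$ of $o_{\min J}$ serves $J$.
\end{lemma}

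\begin{proof}
We construct a walk from $s$. In each of its states $(t,z)$, every point of $z$ will be occupied by the optimum at some time of $I$. This implies, for $t\in I$, that the restriction of $o_t$ to the spaces met by $z$ is $R$-close to $z$. Indeed, in each of these spaces the distance is at most the movement of the corresponding server within $I$, and these movements add up to at most $R$.

Suppose that the walk is in the state $(t,z)$ with $t\in I$. Let $u$ be the first time in $(t,e)$ with $o_u\ne o_t$, or $u=e$ if there is none. Let $t'=\nxt_R(t,z)$.

\emph{Case 1: $t'\ge u$.} Add $J=[t,\min\{t',e\})$ to the partition. By the definition of $t'$, some $x$ that is $R$-close to $z$ serves $J$. Complete $x$ to a configuration with the points of $o_t$ in the other spaces. The result is within distance $2R$ of $o_t$. If $t'\ge e$, we are done. Otherwise take the greedy step to $(t',z)$.

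\emph{Case 2: $t'<u$.} Let $y$ be the restriction of $o_t$ to the spaces met by $z$. It is $R$-close to $z$, so it fails one of $r_t,\dots,r_{t'}$. Let $\tau$ be the first time in $[t,t']$ at which it fails. Then $\tau$ is a pivot of $t$. Since $\tau<u$, the configuration $o_t=o_\tau$ serves $r_\tau$. It does so with a point $p$ outside $y$, and hence in a space that $z$ does not meet. Add $[t,\tau)$ to the partition if it is nonempty; it is served by $o_t$. Take the hint to $(\tau,z\cup\{p\})$. The new point is occupied by the optimum at time $\tau\in I$, as required.

Case 2 occurs at most $k$ times. Each greedy step reaches or passes a new move of the optimum within $I$. There are at most $R$ such moves, since each costs at least $1$. So the construction ends, and every state is reached by an $R$-walk.
\end{proof}

\begin{lemma}\label{lem:partition}
Let $R=2^j$ with $j\ge-1$, and let $I=[s,e)$ satisfy $\cost(I)\le R$. Then $I$ can be partitioned into intervals $J$ such that all pivots of $\min J$ lie in $\cT_R(s)$, and $J$ is served by a configuration $y^J$ with
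\[
d(y^J,o_{\min J})\le4\cost(J).
\]
\end{lemma}

\begin{proof}
If $j=-1$, the optimum does not move within $I$, and we take $J=I$ and $y^J=o_s$. For $j\ge0$, start with the partition of Lemma~\ref{lem:walk}. Each of its intervals satisfies $\cT_{R/2}(\min J)\subseteq\cT_R(s)$. If $\cost(J)>R/2$, keep $J$ and its configuration: we have $2R<4\cost(J)$, and the pivots are covered by Lemma~\ref{lem:count}(a). If $\cost(J)\le R/2$, partition $J$ further by the induction hypothesis.
\end{proof}

\begin{lemma}\label{lem:sparse}
Let $R\in\{1,2,4,\dots\}$ and $\OPT(\rho)\le R$. There is a solution of cost at most $9\OPT(\rho)$ that moves only at times $t\in\cT_R(1)$, and at such a time only onto a point of $r_t$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:partition} to $I=[T]$. Consider first the solution that stays at $y^J$ throughout each interval $J$. We route its moves through the configurations $o_{\min J}$. Its cost is then at most
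\[
\OPT(\rho)+2\sum_Jd(y^J,o_{\min J})\le\OPT(\rho)+8\sum_J\cost(J)\le9\OPT(\rho).
\]

We now postpone its moves. During $J$, maintain a set $x\subseteq y^J$ of occupied points, which is empty at the start of $J$. If $x$ serves $r_t$, do nothing. Otherwise add a point of $y^J\cap r_t$ to $x$ and move the corresponding server there. In the second case the old $x$ serves all earlier requests of $J$ and fails $r_t$. So $t$ is a pivot of $\min J$, and it lies in $\cT_R(1)$. Each server visits a subsequence of its positions in the first solution, so the cost does not increase.
\end{proof}

\subsection{The algorithm}\label{sec:algorithm}

\begin{theorem}\label{thm:sets}
For requests of at most $B$ points, there is a randomized online algorithm with
\[
\E[\ALG(\rho)]\le O\Bigl(k^2\Bigl(\log\tbinom{k+B}k+\log\Gamma\Bigr)\log^3\Gamma\Bigr)\cdot\OPT(\rho),
\qquad\Gamma=2+\min\{k\Delta,\OPT(\rho)\}.
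\]
\end{theorem}

\begin{proof}
Fix a budget $R=2^j$ with $j\ge0$. Let $S_t$ be the set of configurations that serve $r_t$ and whose points all lie in
\[
a\ \cup\bigcup_{u\in\cT_R(1),\ u\le t}r_u .
\]
By Lemma~\ref{lem:count}(b), this set is known at time $t$. Its size is at most $(1+B|\cT_R(1)|)^k$. By Lemma~\ref{lem:count}(c) and $B\le L$, this is at most a number $N$ with
\[
\ln N=O\bigl(k^2\log(2R)\log(2RL)\bigr).
\]

Run $\Chase_{j+4}(a,0)$ on these sets in the space of configurations. Suppose that the first $t$ requests have optimum at most $R$. Lemma~\ref{lem:sparse}, applied to this prefix, gives $\opt(a,0,t)\le9R\le2^{j+4}$. So the procedure is still running at time $t$, and it serves $r_t$. By Theorem~\ref{thm:chase}, its expected cost is $O(k^2\log(2RL)\log^3(2R))\cdot R$. Lemma~\ref{lem:doubling} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
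Take $B=k$ in Theorem~\ref{thm:sets} and use $\binom{2k}k\le4^k$.
\end{proof}

Theorem~\ref{thm:sets} also covers $k$ servers in one space with requests that are sets of $\ell$ points~\cite{CV15}, even if the servers have weights. There $B=k\ell$, so $\log L=O(k\log(2\ell))$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:weighted}]
No checkpoints are needed here. While the optimum is at most $R$, at most $R+k$ distinct points have been requested, because each one that was not covered initially needs a move. Let $S_t$ consist of the configurations that serve $r_t$ and have every server at its initial point or at a point requested so far. Then $|S_t|\le(R+k+1)^k$, and some optimal solution passes through these sets. Theorem~\ref{thm:chase} gives a procedure of expected cost $O(k\log(R+k+1)\log^2(2R))\cdot R$. Now apply Lemma~\ref{lem:doubling}.
\end{proof}

\section{An $\Omega(k^3)$ lower bound}\label{sec:lower}

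Section~\ref{sec:game} proves a lower bound for any instance in which clauses about the heavy servers can be tested. Sections~\ref{sec:tests} and~\ref{sec:wtests} construct the tests for the two problems.

We use good low-density parity-check codes~\cite{Gal63,SS96} in the following form. There are a constant $0<\alpha\le1$ and an integer $c\ge2$ such that, for every large $q$, some binary linear code of length $q$ has dimension and minimum distance at least $\alpha q$, and is defined by at most $q$ parity checks on at most $c$ coordinates each.

\subsection{Revealing a matrix of codewords}\label{sec:game}

Consider binary matrices $H$ with $q$ rows and $b$ columns. A \emph{literal} is a statement $H_{ij}=\beta$ with $\beta\in\{0,1\}$. A \emph{clause} is a disjunction of at least one and at most $c$ literals. Put $P=2^{c+2}q^3b^2$.

\begin{definition}\label{def:system}
A \emph{$(q,b)$-system} is a server instance with $q$ \emph{heavy} servers, each of which pays $W$ for any move. Each placement of the heavy servers makes some set of literals true. It \emph{represents} $H$ if these are exactly the literals that hold in $H$. Each clause has a finite request sequence, its \emph{test}. We require the following.
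\begin{enumerate}[label=(S\arabic*)]
\item Every matrix is represented by some placement. A placement that makes at least one literal true for every entry represents a matrix. If two matrices differ in $h$ rows, then placements that represent them differ in at least $h$ servers.
\item If a solution pays less than $W$ during a test, so that its heavy servers stand still, then their placement makes the clause true.
\item Suppose that the heavy servers represent a matrix that satisfies the clause. Then the test can be served without moving them, at cost at most $qW/P$, from any position of the other servers.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:game}
For large $q$, every randomized algorithm on a $(q,b)$-system has competitive ratio at least $\alpha^2qb/8$.
\end{lemma}

\begin{proof}
The input consists of independent phases. A phase draws a matrix $H^*$ whose columns are independent uniformly random codewords. The entries of $H^*$ in the rows of a fixed information set of the code are independent uniform bits. Let $n\ge\alpha qb$ be their number, and fix an order on them. For $0\le t\le n$, let $F_t$ consist of the following clauses:
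\begin{itemize}
\item for every entry, the clause ``$H_{ij}=0$ or $H_{ij}=1$'';
\item for every column and parity check, at most $2^c$ clauses that express the check;
\item for each of the first $t$ information entries, the clause ``$H_{ij}=H^*_{ij}$''.
\end{itemize}
The phase has rounds $t=0,\dots,n$. Round $t$ makes $q$ passes through the tests of all clauses of $F_t$. The number of tests in a phase is at most $(qb+1)\cdot q\cdot(2^c+2)qb\le P$. By (S3), an offline solution that first moves the heavy servers to represent $H^*$ pays at most $2qW$ in the phase.

Fix the random choices of the algorithm. Call a round \emph{cheap} if the algorithm pays less than $qW$ in it. If round $t$ is cheap, then one of its passes costs less than $W$. By (S1) and (S2), during the first such pass the heavy servers represent a matrix $H^t$ that satisfies $F_t$. In particular, the columns of $H^t$ are codewords.

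Let $t<n$, and condition on all requests up to the end of round $t$. If round $t$ is not cheap, it costs at least $qW$. If it is cheap, then with probability $1/2$ the next information entry of $H^*$ differs from that of $H^t$. In that event, either round $t+1$ is not cheap, or $H^t$ and $H^{t+1}$ have different codewords in some column. In the second case they differ in at least $\alpha q$ rows. So rounds $t$ and $t+1$ together cost at least $\alpha qW/2$ in expectation.

Summing over $t$ counts each round at most twice. Hence a phase has expected cost at least $n\alpha qW/4\ge\alpha^2q^2bW/4$. Averaging over the choices of the algorithm and letting the number of phases grow gives the ratio $\alpha^2qb/8$.
\end{proof}

\subsection{Tests for generalized $k$-server}\label{sec:tests}

Let $q=\lfloor k/4\rfloor$, $b=\lfloor q^2/2\rfloor$, $V=12qP$, and $W=2PV$. All spaces are uniform, and there are $q$ servers of each of the following four kinds.
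\begin{center}
\begin{tabular}{@{}lll@{}}
\hline
Kind & Points & Cost of a move\\
\hline
bit & $\{0,1\}$ & $1$\\
flag & $\{0,1\}$ & $1$\\
name & $\{0,1\}^q$ & $V$\\
heavy & $\{0,1\}^b$ & $W$\\
\hline
\end{tabular}
\end{center}
Every space also has $k+1$ \emph{dummy} points. The remaining $k-4q$ servers have only dummy points, at distance $1$. When heavy server $i$ is at the string $y$, it makes the literals $H_{ij}=y_j$ true for all $j\in[b]$. At a dummy point it makes no literal true. This gives (S1).

The requests below name points in only some of the spaces. Each of them stands for $k+1$ consecutive requests, of which the $h$-th names the $h$-th dummy point in all other spaces. A configuration contains at most $k$ dummy points. So it serves all $k+1$ requests if and only if it serves the original one.

Fix a clause. The points of the heavy servers that make it true form a nonempty set of size at most $c2^b$, which is at most $2^{q^2}$ for large $q$. Fix a map $u\mapsto p(u)$ onto this set from the set of \emph{names} $u=(u_1,\dots,u_q)\in(\{0,1\}^q)^q$. The \emph{batch} of $u$ consists of the following requests.
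\begin{enumerate}[(1)]
\item One request names $p(u)$ and the point $1$ of every flag server.
\item For every $\ell\in[q]$ and $x\in\{0,1\}^q$, the request $\langle\ell,x\rangle$ names the point $0$ of flag server $\ell$ and the point $1-x_i$ of bit server $i$, for every $i$. If $x\ne u_\ell$, it also names the point $x$ of name server $\ell$.
\end{enumerate}
A \emph{sweep} goes through all names in lexicographic order and repeats the batch of each name $V$ times. The test of the clause consists of $W/V$ sweeps.

\begin{lemma}\label{lem:sound}
These tests satisfy (S2).
\end{lemma}

\begin{proof}
Suppose that a solution pays less than $W$ during the test. Then it pays less than $V$ during some sweep, in which its name servers therefore stand still. Choose a name $u$ such that every name server $\ell$ is at $u_\ell$ or at a dummy point. During one of the $V$ repetitions of the batch of $u$, no server moves at all.

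Suppose that some flag server $\ell$ is at $1$ during this repetition. Choose $x$ such that every bit server $i$ is at $x_i$ or at a dummy point. Then only name server $\ell$ could serve $\langle\ell,x\rangle$. This would require it to be at $x\ne u_\ell$, contrary to the choice of $u$. So no flag server is at $1$, and request (1) is served at $p(u)$. This makes the clause true.
\end{proof}

\begin{lemma}\label{lem:complete}
These tests satisfy (S3).
\end{lemma}

\begin{proof}
Some heavy server is at a point $p(u^*)$. Move each name server $\ell$ to $u^*_\ell$, at total cost at most $qV$. During the batches of $u^*$, put all flags at $0$; this serves them.

For $u\ne u^*$, let $\ell$ be the first index with $u_\ell\ne u^*_\ell$. Put flag $\ell$ at $1$, the other flags at $0$, and the bit servers at the bits of $u^*_\ell$. The flags serve request (1) and all $\langle\ell',x\rangle$ with $\ell'\ne\ell$. A bit server serves $\langle\ell,x\rangle$ if $x\ne u^*_\ell$. Name server $\ell$ serves $\langle\ell,u^*_\ell\rangle$, because $u^*_\ell\ne u_\ell$.

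In lexicographic order, the index $\ell$ is nondecreasing before $u^*$ and nonincreasing after it. So a sweep changes the setting of the $2q$ bit and flag servers at most $2q+1$ times, and costs at most $6q^2$. The whole test costs at most
\[
qV+6q^2\,\frac WV=\frac{qW}{2P}+\frac{qW}{2P}=\frac{qW}P.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemmas~\ref{lem:sound} and~\ref{lem:complete}, the instance is a $(q,b)$-system. Lemma~\ref{lem:game} gives the ratio $\alpha^2qb/8=\Omega(k^3)$. Since $P=O(k^7)$, the aspect ratio is $W=24qP^2=O(k^{15})$.
\end{proof}

\subsection{Tests for weighted $k$-server}\label{sec:wtests}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:weighted}]
Let $b=1$ and $q=k-c+1$. Take $c-1$ servers of weight $1$ and $q$ heavy servers of weight $W=2cP=O(k^3)$. The metric is uniform. It has one point for each of the $2q$ literals, and $q+1$ disjoint groups of $c$ dummy points. A literal is true if a heavy server is at its point. Since there are exactly $q$ heavy servers, (S1) holds.

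The test of a clause has one part for each group. In this part, we pad the points of the clause to $c$ points with dummies from the group, and request these $c$ points cyclically $W$ times.

Suppose that the heavy servers stand still and the clause is false. Some group contains no heavy server. In its part, the $c-1$ light servers must move in every cycle, so the test costs at least $W$. This proves (S2). If the clause is true, the light servers can cover the remaining points at cost at most $c-1$ per part. The total is at most $(q+1)(c-1)\le qW/P$, which proves (S3). Lemma~\ref{lem:game} gives the ratio $\Omega(k)$.
\end{proof}

\section{Concluding remarks}

The randomized ratio of generalized $k$-server is $\Theta(k\log k)$ at aspect ratio $1$~\cite{Hwa26}, $\widetilde\Theta(k^3)$ at a sufficiently large polynomial aspect ratio, and a tower when the aspect ratio is unrestricted~\cite{CCC26}. We have not determined the logarithmic factors. Our bounds differ by $O(\log^3k)$ at polynomial aspect ratio, and our lower bounds do not grow with $\Delta$ beyond that point.

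For weighted $k$-server, our bound depends on both the weights and the aspect ratio of the metric. We do not know whether a ratio polynomial in $k$ and in the logarithm of the weight ratio is possible on every metric. We have also made no attempt to bound the running time of the algorithms.

\section*{AI usage disclosure}

The results and the text of this paper were produced by an AI system. The proofs have not been refereed or formally verified.

\end{document}
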